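\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\dif}{\,\mathrm{d}}
\newcommand*{\inv}{^{-1}}
\newcommand*{\AG}{\mathcal{G}}
\newcommand*{\TG}{\mathcal{T}}
\newcommand*{\MG}{\mathcal{M}}
\newcommand*{\U}{\mathcal{U}}
\newcommand*{\ip}[2]{\langle #1,#2\rangle}
\newcommand*{\red}[3]{\langle #1|#2\rangle_{#3}}
\DeclareMathOperator{\cplx}{cplx}
\newcommand{\folner}{F\o{}lner}

\begin{document}

\title[Norm convergence by almost orthogonality]{Norm convergence of multiple ergodic averages by almost orthogonality}
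\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of Zorin-Kranich's extension of Walsh's norm convergence theorem to locally compact amenable groups.
Its analytic part is a single estimate for the total oscillation of the averages over finitely many separated scales, obtained from the Cauchy--Schwarz inequality.
The same estimate bounds the number of $\epsilon$-jumps of Walsh's averages by a power of $1/\epsilon$.
\end{abstract}
\maketitle

\section{Introduction}
Bergelson and Leibman \cite{BL02} conjectured that polynomial multiple ergodic averages of nilpotent group actions converge in norm.
Walsh confirmed this.
\begin{theorem*}[\cite{Wal12}]
If $T_1,\dots,T_k$ are polynomial sequences in a nilpotent group of measure-preserving transformations of a probability space $(X,\mu)$, viewed as operators on functions, then
\[
\frac1N\sum_{n=1}^N \prod_{i=1}^k T_i(n)f_i
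\]
has a limit in $L^2(X)$ whenever $f_1,\dots,f_k$ are bounded.
\end{theorem*}
The study of such averages goes back to Furstenberg \cite{Fur77}.
Among the cases settled earlier are those of Host and Kra \cite{HK05}, Ziegler \cite{Zie07}, and Tao \cite{Tao08}.
Zorin-Kranich \cite{ZK16} carried Walsh's argument over to amenable groups and added a second class of averages, which Bergelson, McCutcheon, and Zhang \cite{BMZ97} had treated for two actions.
Our aim is a simpler proof of his theorem in its full generality.

The following notation is in force throughout.
The group $\AG$ is locally compact and amenable, with no countability assumption.
Its left Haar measure is written $|\cdot|$ or $\mathrm{d}g$, and $\E_\Phi u=|\Phi|\inv\int_\Phi u(g)\dif g$.
The group $\TG$ consists of unitary operators on the $L^2$ space of a probability space $(X,\mu)$, each of which restricts to an isometric algebra automorphism of $L^\infty(X)$.
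The remaining terms are defined in \S\ref{sec:folner} and \S\ref{sec:complexity}.

\begin{theorem}[{\cite[Theorem 1.1]{ZK16}}]
\label{thm:main}
Consider measurable maps $T_1,\dots,T_k\colon\AG\to\TG$ of either of the following two kinds.
\begin{enumerate}
\item\label{case:poly} Each $T_i$ is polynomial, and $\TG$ is nilpotent.
\item\label{case:comm} $T_i=S_1\cdots S_i$ for pairwise commuting antihomomorphisms $S_1,\dots,S_k\colon\AG\to\TG$.
\end{enumerate}
Given $f_0,\dots,f_k\in L^\infty(X)$, put
\begin{equation}
\label{eq:integrand}
u(g)=f_0\cdot T_1(g)f_1\cdots T_k(g)f_k.
\end{equation}
Then there is a function in $L^2(X)$ to which $\E_{\Phi_\alpha}u$ converges in norm for every left \folner{} net $(\Phi_\alpha)$.
\end{theorem}

Earlier proofs express a structured part of the average through averages of simpler expressions.
Their main difficulty is that convergence of the simpler expressions need not survive the limits taken in this process.
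Walsh and Zorin-Kranich overcome it with metastability, a Hahn--Banach decomposition, and an iterated pigeonhole argument.
Tao \cite{Tao12} uses nonstandard analysis.
Austin, working with discrete groups, uses couplings for polynomial maps \cite{Aus15} and sated extensions for commuting actions \cite{Aus16}.
Liu \cite[Lemma 3.1]{Liu26} has recently put the inductive step in operator form, with a proof by compactness and energy decrement.

We avoid all of these devices by changing the induction hypothesis.
For functions bounded by one we prove that
\begin{equation}
\label{eq:intro}
\sum_{l=1}^K\|\E_{\Phi_l}u-\E_{\Phi_l'}u\|_2\leq 4K^{1-\theta}
\end{equation}
with some $\theta>0$, whenever each pair of sets $\Phi_l,\Phi_l'$ is nearly invariant under the preceding ones.
The left-hand side is a seminorm in $u$, so the bound passes to averages of integrands at no cost.
The inductive step then amounts to expanding the square of one sum (Theorem~\ref{thm:oscillation}).
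No function is decomposed, and no limit is taken before the final paragraph of the proof.

The reduction that drives the induction, and the dual functions from which it arises, are due to Walsh.
So is the finiteness of complexity, which we prove by a shorter version of the inductions in \cite{Wal12,ZK16}; these descend from Bergelson's PET \cite{Ber87}.
The principle that many almost orthogonal vectors cannot all correlate with one function is classical.
It also underlies Walsh's decomposition, which builds on \cite{Gow10} and applies it to separating functionals.
Power savings in the number of scales were obtained by induction and Cauchy--Schwarz for the simplex Hilbert transform in \cite{DKT19}, and jumps between distant scales were studied in \cite{Tow19,War21}.
What is new here is the use of \eqref{eq:intro} as the hypothesis of Walsh's induction, and its direct proof.

As a by-product, Corollary~\ref{cor:jumps} bounds the number of jumps of Walsh's averages, as asked for by Avigad and Rute \cite{AR15} (see \cite[\S6]{Tow19}).
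For linear iterates of commuting transformations a non-explicit bound was proved in \cite{Tow19}, and bounds stronger than ours in \cite{DDRST26}.
We know of no earlier bound in the general nilpotent case.

\section{Almost orthogonality in the mean ergodic theorem}
\label{sec:vn}
This section shows the method in its simplest instance and is not used later.
Let $U$ be a unitary operator on a real Hilbert space, let $\|f\|\leq1$, and put $A_N=\frac1N\sum_{n=1}^NU^n$.
Take positive integers $N_l\leq N_l'$, $1\leq l\leq K$, with $N_{l+1}\geq2KN_l'$, and define
\[
\Delta_l=\tfrac12(A_{N_l}-A_{N_l'}),\qquad b_l=\Delta_lf,\qquad\sigma_l=\Delta_l^*b_l.
\]
If $i<l$ and $1\leq n\leq N_i'$, then $\|U^n\sigma_l-\sigma_l\|\leq2n/N_l\leq1/K$.
Therefore $\ip{\sigma_i}{\sigma_l}=\ip{b_i}{\Delta_i\sigma_l}\leq1/K$, and
\[
\sum_l\|b_l\|^2=\Big\langle f,\sum_l\sigma_l\Big\rangle\leq\Big\|\sum_l\sigma_l\Big\|\leq\sqrt{2K}.
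\]
If $(A_Nf)$ were not Cauchy, we could keep all $\|b_l\|$ above a fixed positive number with $K$ arbitrarily large.
This proves von Neumann's theorem.

For multiple averages the individual terms $\Delta_i\sigma_l$ need not be small.
They are, however, close to averages of oscillations of simpler integrands, and these integrands do not depend on $i$.
The induction hypothesis will thus control their sum over $i$, which is all that is needed.

\section{\folner{} sets and measurability}
\label{sec:folner}
A non-null compact set $\Phi\subset\AG$ is \emph{$(Z,\delta)$-invariant} if $|g\Phi\mathbin{\triangle}\Phi|\leq\delta|\Phi|$ for all $g\in Z$.
A \emph{left \folner{} net} is a net of non-null compact sets that is eventually $(Z,\delta)$-invariant for each compact $Z\subset\AG$ and each $\delta>0$.

\begin{definition}
Pairs $(\Phi_1,\Phi_1'),\dots,(\Phi_K,\Phi_K')$ of non-null compact sets are \emph{lacunary} if, for every $l$, both $\Phi_l$ and $\Phi_l'$ are $\big(\bigcup_{i<l}(\Phi_i\cup\Phi_i'),1/K\big)$-invariant.
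\end{definition}
For lacunary pairs the kernels $\phi_l=\frac12\big(1_{\Phi_l}/|\Phi_l|-1_{\Phi_l'}/|\Phi_l'|\big)$ satisfy $\int\phi_l=0$, $\int|\phi_l|\leq1$, and
\begin{equation}
\label{eq:invariance}
\int|\phi_l(gh)-\phi_l(h)|\dif h\leq\frac1K
\qquad\text{if } i<l\text{ and }\phi_i(g)\neq0.
\end{equation}

Elements of $\TG$ send indicator functions to indicator functions, so they preserve real-valued functions.
By multilinearity we may therefore assume that $f_0,\dots,f_k$ lie in the unit ball $B$ of the real space $L^\infty(X)$, and all functions on $X$ will be real from now on.
The set $B$ is closed, convex, and symmetric in $L^2(X)$.
It is stable under $\TG$ and under multiplication, and multiplication is $L^2$-continuous on it.

A function $\AG\to L^2(X)$ is called \emph{measurable} if it is Bochner measurable on compact sets.
A map $T\colon\AG\to\TG$ is called measurable if the functions $g\mapsto T(g)^{\pm1}f$ are measurable for all $f\in L^2(X)$.\footnote{For separable $L^2(X)$ this is equivalent to weak measurability, by Pettis's theorem.
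In general it follows from measurability for the strong operator topology: inversion of unitaries is strongly continuous, and a measurable map from a Radon measure space to a metric space is Lusin measurable \cite{Fre81}.}
Approximation by simple functions shows that $g\mapsto T(g)w(g)$ is measurable when $T$ and $w$ are, and that products of measurable $B$-valued functions are measurable.
In particular, the measurable maps $\AG\to\TG$ form a group $\MG$ under pointwise multiplication, whose identity we denote by $1$.
The right translations $R_hT(g)=T(gh)$ are automorphisms of $\MG$.

\section{Complexity}
\label{sec:complexity}
This section is purely algebraic.
We attach Walsh's complexity to the integrand itself rather than to a tuple of maps.

\begin{definition}
\label{def:complexity}
A measurable function $u\colon\AG\to B$ has \emph{complexity at most $0$} if it is constant.
It has \emph{complexity at most $c+1$} if it has complexity at most $c$, or if
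\[
u(g)=v(g)\cdot T(g)f
\]
with $v\colon\AG\to B$ measurable, $T\in\MG$, and $f\in B$, in such a way that all the functions
\begin{equation}
\label{eq:reduced}
u_{h,b}(g)=v(g)\cdot T(g)T(gh)\inv\big(b\cdot v(gh)\big),\qquad h\in\AG,\ b\in B,
\end{equation}
have complexity at most $c$.
We write $\cplx u$ for the least $c$ such that $u$ has complexity at most $c$, with $\cplx u=\infty$ if there is none.
\end{definition}

For $Y\subset\MG$ and $n\geq1$ let $\U_n(Y)$ be the set of products of at most $n$ functions of the form $g\mapsto S(g)f$ with $S\in Y$ and $f\in B$.
Put
\[
\cplx_nY=\sup\{\cplx u:u\in\U_n(Y)\},
\]
which is non-decreasing in $n$.
The \emph{derivative} and Walsh's \emph{reduction} are given by
\begin{equation}
\label{eq:reduction}
D_hS=S\inv R_hS,\qquad
\red TSh=T\,R_h(T\inv S)=S\,D_h(T\inv S).
\end{equation}
We say that $T$ \emph{preserves} $Y$ if $\red TSh\in Y$ for all $S\in Y$ and $h\in\AG$.
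A set of maps preserves $Y$ if each of its elements does.

\begin{lemma}
\label{lem:one}
If $1\in Y\subset\MG$ and $T\in\MG$ preserves $Y$, then
\[
\cplx_n(Y\cup\{T\})\leq\cplx_{2n+1}Y+1.
\]
\end{lemma}
\begin{proof}
Let $u\in\U_n(Y\cup\{T\})$.
Merging the factors that involve $T$, we can write $u(g)=v(g)\cdot T(g)f$, where $f\in B$ and $v(g)=\prod_jS_j(g)f_j$ belongs to $\U_n(Y)$.
Then
\[
u_{h,b}(g)=v(g)\cdot\red T1h(g)b\cdot\prod_j\red T{S_j}h(g)f_j,
\]
so that $u_{h,b}\in\U_{2n+1}(Y)$.
\end{proof}

\subsection{Commuting actions}
In case \eqref{case:comm} of Theorem~\ref{thm:main} the hypotheses read $S_i(gh)=S_i(h)S_i(g)$, and $S_i(g)S_j(h)=S_j(h)S_i(g)$ for $i\neq j$.
The next computation is taken from \cite{ZK16}.

\begin{proposition}
\label{prop:commuting}
In case \eqref{case:comm} the function \eqref{eq:integrand} has complexity at most $k$.
\end{proposition}
\begin{proof}
Put $T_0=1$ and $Y_i=\{T_jt:0\leq j\leq i,\ t\in\TG\}$.
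Each $T_i$ is an antihomomorphism, so for $j<i$ we have
\[
\red{T_i}{T_jt}h(g)=T_i(h)\inv T_j(h)\,T_j(g)\,t=T_j(g)\,T_i(h)\inv T_j(h)\,t.
\]
The second equality holds because $T_i\inv T_j=(S_{j+1}\cdots S_i)\inv$.
Thus $T_i$ preserves $Y_{i-1}$.
Moreover $\U_n(Y_i)=\U_n(Y_{i-1}\cup\{T_i\})$, since $tB=B$ for $t\in\TG$.
Starting from $\cplx_nY_0=0$, Lemma~\ref{lem:one} now gives $\cplx_nY_i\leq i$ for all $n$, by induction on $i$.
\end{proof}

\subsection{Polynomial mappings}
A map $T\colon\AG\to\TG$ is \emph{polynomial of degree at most $d$} if $D_{h_1}\cdots D_{h_{d+1}}T=1$ for all $h_1,\dots,h_{d+1}\in\AG$.
A map that is polynomial with respect to a prefiltration of length $d$, in the sense of \cite{ZK16}, has this property by definition.

\begin{proposition}
\label{prop:polynomial}
Let $\TG$ be nilpotent of class at most $s$, and let $T_1,\dots,T_k\in\MG$ be polynomial of degree at most $d$.
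Then the complexity of \eqref{eq:integrand} is bounded in terms of $k$, $s$, and $d$.
\end{proposition}

The proof rests on two lemmas.
The first is a weak form of Leibman's theorem on groups of polynomial maps \cite{Lei02}, for which we give a direct argument.

\begin{lemma}
\label{lem:chain}
Under these assumptions there are subgroups $P_1\geq\dots\geq P_L=\{1\}$ of $\MG$, with $L=s(d+1)+1$, such that $T_1,\dots,T_k\in P_1$ and $D_hP_m\subset P_{m+1}$ for all $m<L$ and $h\in\AG$.
\end{lemma}
\begin{proof}
Call a decreasing sequence $(P_m)_{m\geq1}$ of subgroups of $\MG$ \emph{admissible} if $[P_p,P_q]\subset P_{p+q}$ for all $p,q$, and each $P_m$ contains all derivatives of order $m-1$ of $T_1,\dots,T_k$.
The group $\MG$ is nilpotent of class at most $s$.
If $(\Gamma_j)_{j\geq1}$ is its lower central series, then $(\Gamma_{\lceil m/(d+1)\rceil})_{m\geq1}$ is admissible.
Hence the termwise intersection $(P_m)$ of all admissible sequences is admissible and has $P_L=\{1\}$.

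By minimality, it suffices to check that the decreasing sequence
\[
P_m'=\{x\in P_m:R_hx\in xP_{m+1}\text{ for all }h\in\AG\}
\]
is admissible too.
Each $P_m'$ is a subgroup, because $R_h$ is a homomorphism and $P_{m+1}$ is normal in $P_1$.
It contains the derivatives of order $m-1$, because those of order $m$ lie in $P_{m+1}$.
Finally, let $x\in P_p'$ and $y\in P_q'$, and write $R_hx=x\xi$, $R_hy=y\eta$ with $\xi\in P_{p+1}$, $\eta\in P_{q+1}$.
In the quotient $P_1/P_{p+q+1}$ the element $\xi$ commutes with $y$ and $\eta$, the element $\eta$ commutes with $x$, and $[x,y]=x\inv y\inv xy$ is central.
In that quotient we therefore have
\[
R_h[x,y]=[x\xi,y\eta]=\xi\inv\eta\inv[x,y]\xi\eta=[x,y],
\]
which shows that $[x,y]\in P_{p+q}'$.
\end{proof}

The second lemma extends Lemma~\ref{lem:one} from a single map to a coset.

\begin{lemma}
\label{lem:coset}
Let $(P_m)$ be as in Lemma~\ref{lem:chain}.
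For $1\leq m\leq L$ and $n\geq1$ there is an integer $N=N_m(n)\geq1$, depending only on $L-m$ and $n$, such that
\[
\cplx_n(Y\cup C)\leq\cplx_NY+N
\]
whenever $1\in Y\subset\MG$ and $C$ is a left coset of $P_m$ that preserves $Y$.
\end{lemma}
\begin{proof}
We use descending induction on $m$.
The case $m=L$ is Lemma~\ref{lem:one}.
Let $m<L$ and $u\in\U_n(Y\cup C)$.
Since $u$ involves at most $n$ maps, there are left cosets $C_1,\dots,C_n\subset C$ of $P_{m+1}$, not necessarily distinct, such that $u\in\U_n(Y_n)$, where
\[
Y_j=Y\cup C_1\cup\dots\cup C_j.
\]
If $T\in C$ and $S\in C_j$, then $T\inv S\in P_m$, so \eqref{eq:reduction} gives $\red TSh\in SP_{m+1}=C_j$.
Thus $C$ preserves every $Y_j$, and in particular $C_{j+1}$ preserves $Y_j$.
Set $n_0=n$ and $n_{j+1}=N_{m+1}(n_j)$.
Applying the induction hypothesis $n$ times, we obtain
\[
\cplx u\leq\cplx_{n_0}Y_n\leq\cplx_{n_1}Y_{n-1}+n_1\leq\dots\leq\cplx_{n_n}Y+n_1+\dots+n_n.
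\]
So $N=n_1+\dots+n_n$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:polynomial}]
By \eqref{eq:reduction}, $P_m$ preserves $P_{m+1}$.
Lemma~\ref{lem:coset} with $Y=P_{m+1}$ and $C=P_m$ gives $\cplx_nP_m\leq\cplx_NP_{m+1}+N$, where $N=N_m(n)$.
Since $\cplx_nP_L=0$ for all $n$, it follows that $\cplx_nP_1$ is bounded in terms of $n$ and $L$.
The function \eqref{eq:integrand} lies in $\U_{k+1}(P_1)$.
\end{proof}

\section{Oscillation of averages of finite complexity}
\label{sec:oscillation}
The following estimate is the whole analytic content of Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:oscillation}
If $\cplx u\leq c$ and the pairs $(\Phi_l,\Phi_l')$, $1\leq l\leq K$, are lacunary, then \eqref{eq:intro} holds with $\theta=4^{-c}$.
Equivalently,
\[
\sum_{l=1}^K\Big\|\int u(g)\phi_l(g)\dif g\Big\|_2\leq2K^{1-4^{-c}}.
\]
\end{theorem}
\begin{proof}
We fix the pairs and induct on $c$.
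For constant $u$ every term vanishes, since $\int\phi_l=0$.
Assume the estimate for $c$ and put $\theta=4^{-c}$.
It suffices to treat $u(g)=v(g)\cdot T(g)f$ as in Definition~\ref{def:complexity}, with $\cplx u_{h,b}\leq c$ for all $h$ and $b$.
Define
\[
b_l=\int u(g)\phi_l(g)\dif g,\qquad
w_l(g)=T(g)\inv\big(b_l\cdot v(g)\big),\qquad
\sigma_l=\int w_l(g)\phi_l(g)\dif g.
\]
All of these lie in $B$, because $\int|\phi_l|\leq1$.
Since $T(g)$ is unitary, we have the two identities
\begin{align}
\ip f{w_l(g)}&=\ip{u(g)}{b_l},\label{eq:id1}\\
\ip{w_i(g)}{w_l(gh)}&=\ip{b_i}{u_{h,b_l}(g)}.\label{eq:id2}
\end{align}

Let $i<l$.
The shear $(g,h)\mapsto(g,gh)$ preserves the left Haar measure of $\AG\times\AG$, so
\[
\ip{\sigma_i}{\sigma_l}=\iint\ip{w_i(g)}{w_l(gh)}\,\phi_i(g)\phi_l(gh)\dif h\dif g.
\]
The inner product in the integrand has absolute value at most one.
By \eqref{eq:invariance}, replacing $\phi_l(gh)$ by $\phi_l(h)$ thus changes the integral by at most $1/K$.
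Now \eqref{eq:id2} and Fubini's theorem, applied to a bounded function with compact support, give
\[
\ip{\sigma_i}{\sigma_l}\leq\frac1K+\int\Big\langle b_i,\int u_{h,b_l}(g)\phi_i(g)\dif g\Big\rangle\,\phi_l(h)\dif h.
\]
The function $u_{h,b_l}$ does not depend on $i$ and has complexity at most $c$.
Summing over $i<l$ and using the induction hypothesis, we get
\[
\sum_{i<l}\ip{\sigma_i}{\sigma_l}\leq1+\sup_{h\in\AG}\sum_{i=1}^K\Big\|\int u_{h,b_l}(g)\phi_i(g)\dif g\Big\|_2\leq1+2K^{1-\theta}.
\]
Consequently
\[
\Big\|\sum_l\sigma_l\Big\|_2^2\leq K+2K\big(1+2K^{1-\theta}\big)\leq7K^{2-\theta}.
\]
On the other hand, \eqref{eq:id1} yields $\ip f{\sigma_l}=\|b_l\|_2^2$.
Two applications of the Cauchy--Schwarz inequality give
\[
\Big(\sum_l\|b_l\|_2\Big)^2\leq K\sum_l\|b_l\|_2^2=K\Big\langle f,\sum_l\sigma_l\Big\rangle\leq\sqrt7\,K^{2-\theta/2}.
\]
Hence $\sum_l\|b_l\|_2\leq2K^{1-\theta/4}$, which is the estimate for $c+1$.
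\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:commuting} or~\ref{prop:polynomial}, $c=\cplx u$ is finite.
Let $\epsilon>0$ and $K=\lceil(4/\epsilon)^{4^c}\rceil$, so that $K\epsilon\geq4K^{1-4^{-c}}$.
We claim that there is a compact set $Z\subset\AG$ such that
\[
\|\E_\Phi u-\E_{\Phi'}u\|_2\leq\epsilon
\qquad\text{for all $(Z,1/K)$-invariant sets $\Phi,\Phi'$.}
\]
If not, we can choose $K$ pairs violating this inequality one after another, each time taking for $Z$ the union of the sets already chosen.
These pairs are lacunary and make the left-hand side of \eqref{eq:intro} larger than $K\epsilon$, contrary to Theorem~\ref{thm:oscillation}.

Every left \folner{} net is eventually $(Z,1/K)$-invariant.
As $\epsilon$ was arbitrary, the averages along each such net are Cauchy in $L^2(X)$, and the limits along any two nets coincide.
\end{proof}

We finish with the bound on jumps.
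By Proposition~\ref{prop:polynomial} it applies to Walsh's averages of functions in $B$, with $c$ depending only on the number of maps, their degree, and the nilpotency class.

\begin{corollary}
\label{cor:jumps}
Let $\AG=\Z$, $\cplx u\leq c$, $0<\epsilon\leq1$, and $a_N=\frac1N\sum_{n=1}^Nu(n)$.
If $N_0<\dots<N_J$ and $\|a_{N_j}-a_{N_{j-1}}\|_2>\epsilon$ for $1\leq j\leq J$, then
\[
J=O_c\big(\epsilon^{-4^c-1}\log(2/\epsilon)\big).
\]
\end{corollary}
\begin{proof}
For $N<N'$ we have $\|a_N-a_{N'}\|_2\leq2(1-N/N')$, so $N_{j-1}/N_j\leq e^{-\epsilon/2}$.
Let $K=\lceil(4/\epsilon)^{4^c}\rceil$ and $r=1+\lceil2\epsilon\inv\log(2K)\rceil$, and suppose that $J\geq Kr$.
Then $2N_{(l-1)r}/N_{lr-1}\leq1/K$ for $1\leq l\leq K$.
The pairs $\Phi_l=\{1,\dots,N_{lr-1}\}$, $\Phi_l'=\{1,\dots,N_{lr}\}$ are therefore lacunary, and they contradict Theorem~\ref{thm:oscillation} as before.
Hence $J<Kr$.
\end{proof}

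\end{document}
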